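\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\unif}{\mathrm{unif}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

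\title{An $O(n^{0.13})$-Coloring Algorithm for $3$-Colorable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that uses $O(n^{0.13})$ colors on any $3$-colorable graph with $n$ vertices. The best earlier bound is $O(n^{0.1537})$, due to Deguchi, Kawarabayashi, Yoneda, and Yoneda (2026).

The algorithm rounds a semidefinite program and needs no separate routine for dense graphs. It replaces the usual Gaussian vector by a Gaussian random walk, and tests each vertex against a drift adapted to its neighborhood. The analysis rests on two applications of the entropic Brascamp--Lieb inequality. All numerical inequalities can be checked by hand.
\end{abstract}

\section{Introduction}

A proper coloring of a graph $G=(V,E)$ gives different colors to the two ends of each edge. Minimizing the number of colors is a basic problem of combinatorial optimization, and it is already NP-complete to decide whether three are enough~\cite{GJS74}.

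\subsection{Approximation Algorithms}

On general $n$-vertex graphs, approximating the chromatic number within $n^{1-\varepsilon}$ is NP-hard for each fixed $\varepsilon>0$~\cite{Zuc06}. Much of the literature therefore studies a promise version: the input is known to be $3$-colorable, and we want to color it in polynomial time with few colors. Using five colors is NP-hard~\cite{BKO19}, and recent preprints~\cite{FMW26,OAI26} claim the same for every constant. All known polynomial-time algorithms need a number of colors that grows as a power of $n$.

\subsection{Polynomial-Time Coloring of \texorpdfstring{$3$}{3}-Colorable Graphs}

Table~\ref{tab:history} shows how this power has decreased.

\begin{table}[ht]
\centering\small
\caption{Exponents for coloring $3$-colorable graphs in polynomial time, up to logarithmic factors. The preprints \cite{MM26,NT26,Ana26,Son26} of autumn 2026 give the exponents $0.1780$, $0.1751$, $0.1740$, and $0.1653$, respectively.}
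\label{tab:history}
\begin{tabular}{|c|c|l|}
\hline
Paper & Exponent & Main ingredient\\
\hline
\cite{Wig82} & $1/2$ & Neighborhoods are bipartite.\\
\cite{Blu94} & $3/8$ & Second neighborhoods and notions of progress.\\
\cite{KMS98} & $1/4$ & Vector coloring and Gaussian rounding.\\
\cite{BK97} & $3/14$ & Combination of the two preceding methods.\\
\cite{ACC06} & $0.2111$ & Gaussian covers along two-edge walks.\\
\cite{Chl07} & $0.2072$ & Higher levels of SDP hierarchies.\\
\cite{KT17} & $0.2000$ & Sparse cuts in dense graphs.\\
\cite{KTY24} & $0.1975$ & Side cuts in dense graphs.\\
\cite{BHL27} & $0.1954$ & Gaussian covers along three-edge walks.\\
\cite{DKYY26} & $0.1537$ & Local maxima, cover lifting, and band rounding.\\
\textbf{This paper} & $\mathbf{0.13}$ & Rounding with a drift, analyzed by entropy.\\
\hline
\end{tabular}
\end{table}

\paragraph{Large degree and combinatorics.}
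The recent bounds all split the problem according to degree. Graphs of large minimum degree are handled combinatorially, and the strongest such routine is that of Kawarabayashi, Thorup, and Yoneda~\cite{KTY24}.

\paragraph{Small degree and SDP.}
For graphs of small maximum degree, Karger, Motwani, and Sudan~\cite{KMS98} use semidefinite programming (SDP) to find unit vectors $v_x$ with $\ip{v_x}{v_y}\le-\frac12$ on edges. They keep the vertices with a large projection on a Gaussian vector, and then remove conflicts. Arora, Chlamt\'a\v{c}, and Charikar~\cite{ACC06} showed that a failure of this rounding forces geometric structure, which can be propagated along walks. Deguchi, Kawarabayashi, Yoneda, and Yoneda~\cite{DKYY26} propagate it along long walks and strengthen the SDP. With a computer-assisted analysis and the routine of~\cite{KTY24}, they reach $O(n^{0.1537})$ colors.

\subsection{Our Results}

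We give a rounding algorithm that applies to graphs of any degree.

\begin{theorem}\label{thm:is}
Fix $C>0$. There is a randomized polynomial-time algorithm that, given a $3$-colorable graph on $n$ vertices, finds an independent set of size $n^{0.8701-o(1)}$ with probability at least $1-n^{-C}$.
\end{theorem}

Repeated application gives our main result.

\begin{theorem}\label{thm:coloring}
Fix $C>0$. There is a randomized polynomial-time algorithm that, given a $3$-colorable graph on $n$ vertices, finds a proper coloring with $O(n^{0.13})$ colors with probability at least $1-n^{-C}$.
\end{theorem}

\begin{proof}
While $m>n^{0.13}$ vertices are uncolored, apply Theorem~\ref{thm:is} to them with the constant $8(C+1)$, and spend one color on the output. For large $n$, each call returns at least $m^{0.87}$ vertices, except with probability $n^{-C-1}$. Thus $O(m^{0.13})$ colors halve the number of uncolored vertices, and these amounts sum to $O(n^{0.13})$. Give each of the last $n^{0.13}$ vertices its own color.
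\end{proof}

Some vector $3$-colorable graphs have chromatic number $\Omega(n^{0.157})$~\cite{FLS04}, so these theorems cannot follow from the basic SDP alone. We add one matrix inequality per edge, a variant of a constraint from~\cite{DKYY26}. Whether $O(n^\varepsilon)$ colors are achievable for every $\varepsilon>0$, as conjectured in~\cite{DKYY26}, remains open.

\subsection{Organization}

Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:prelim} introduces the SDP and the entropy inequalities. Section~\ref{sec:main} describes the algorithm and proves Theorem~\ref{thm:is}. Appendix~\ref{sec:impl} shows that the three preprocessing steps take polynomial time.

\section{Overview of Proof}\label{sec:overview}

Suppose that $\ip{v_x}{v_y}=-\frac12$ on edges, and write $v_y=-\frac12v_x+\frac{\sqrt3}2r_{xy}$. Let $\cU_x$ be the span of the residuals $r_{xy}$ at $x$. In an actual $3$-coloring, the three lines $\cU_x$, $\cU_y$, and $\R(v_y-v_x)$ meet at $60^\circ$, so their projections sum to $\frac32\Id$. Our SDP keeps this as an upper bound. The Brascamp--Lieb inequality turns it into an \emph{edge inequality} for relative entropy: distorting a Gaussian vector on both $\cU_x$ and $\cU_y$ costs at least $\frac43$ times the average of the two separate costs.

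\paragraph{Our algorithm.}
For each vertex $x$, we define a soft maximum $M_x(g)$ of the projections $\ip{g}{r_{xy}}$, adjusted by prices on the edges. We then compute a drift that steers a random walk toward small values of $M_x$. The rounding draws one Gaussian walk $W$. Each vertex $x$ has its own alternative law for $W$, in which the walk drifts at speed $t$, mostly along $v_x$ and partly in the direction that lowers $M_x$. The vertex becomes a candidate with probability proportional to its likelihood ratio, which is about $e^{-t^2/2}$ on average. We delete a maximal matching from the candidates and return the rest.

\paragraph{Proof approach.}
The \emph{neighborhood value} $\Lambda_x$ is the least expected value of $M_x$ under a distorted Gaussian law, plus a charge for the distortion. We bound its average from above unconditionally, and from below when the rounding fails. The two bounds are incompatible when $e^{t^2/2}=n^{0.1299}$.

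\paragraph{The upper bound.}
Let a Gaussian vector $g$ choose an edge $(X,Y)$ for which $\ip{g}{v_Y-v_X}$ is large. The vertex $X$ has entropy at most $\log n$. By the edge inequality, this budget must pay at once for the projection of $g$ on the edge, for the distortion of $g$ on $\cU_X$, and for part of the entropy of $Y$ given $X$. Hence a cheap distortion makes $M_X$ small. This one extremal choice takes the place of the walks used in earlier work.

\paragraph{The lower bound.}
If the rounding fails, almost all candidates are matched. A random matching edge then gives a triple $(W,X,Y)$ that is symmetric in $X$ and $Y$. Both ends have projection close to $t$, so $r_{XY}$ has projection close to $\sqrt3t$, even though the drift was working against it. The edge inequality also shows that $Y$ has more entropy than can be read off from $W$ on $\cU_X$. Both effects raise the soft maximum, and so $\Lambda_X$ is large.

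\section{Preliminaries}\label{sec:prelim}

We write $n=|V|$, $N(x)$ for the neighborhood of $x$, and $\vec E$ for the set of ordered pairs $(x,y)$ with $xy\in E$. A \emph{random edge} is a random element $(X,Y)$ of $\vec E$. It is \emph{symmetric} if $(Y,X)$ has the same law. Logarithms are natural, $n$ is sufficiently large, and all asymptotic estimates are uniform over graphs. Real arithmetic, elementary functions, and Gaussian samples have unit cost. We do not assume an exact solution of the SDP.

\subsection{Vector Coloring and SDP Relaxation}

\begin{definition}\label{def:frame}
A \emph{framed vector coloring} consists of unit vectors $v_x$ for $x\in V$, and unit vectors $r_{xy}$ and $s_{xy}=-s_{yx}$ for $(x,y)\in\vec E$, all in $\R^d$ with $d\le2n^2$. Let $\cU_x=\operatorname{span}\{r_{xy}:y\in N(x)\}$, and let $P_x$ be the orthogonal projection onto $\cU_x$. For all $(x,y)\in\vec E$ we require
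\begin{gather}
v_x\perp\cU_x,\qquad
\Bigl\lVert r_{xy}-\frac{2v_y+v_x}{\sqrt3}\Bigr\rVert\le n^{-3},\qquad
\Bigl\lVert s_{xy}-\frac{v_y-v_x}{\sqrt3}\Bigr\rVert\le n^{-3},\label{eq:residual}\\
P_x+P_y+s_{xy}s_{xy}^{\mathsf T}\preceq\tfrac32\Id.\label{eq:frame}
\end{gather}
\end{definition}

\begin{lemma}\label{lem:sdp}
A framed vector coloring of a $3$-colorable graph can be computed in polynomial time.
\end{lemma}

The proof is in Appendix~\ref{sec:impl-sdp}. From \eqref{eq:residual} we also get
\begin{equation}\label{eq:split}
\norm{2s_{xy}-r_{xy}+\sqrt3\,v_x}\le3n^{-3}.
\end{equation}
We only pair these error vectors with random vectors of expected norm $O(n)$, so they contribute $O(n^{-2})$ to expectations.

\subsection{Entropy Notation and Bounds}

We write $H$ for Shannon entropy, $\MI$ for mutual information, $\KL$ for relative entropy, and $\gamma$ for the standard Gaussian measure on the space under discussion. For a random vector $\zeta$ and a discrete random variable $A$, put
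\[
\D(\zeta)=\KL(\operatorname{law}(\zeta)\,\|\,\gamma),\qquad
\D(\zeta\mid A)=\E_A\,\KL(\operatorname{law}(\zeta\mid A)\,\|\,\gamma).
\]
The space may depend on $A$. For example, in $\D(P_X\zeta\mid X)$ the reference measure is the standard Gaussian on $\cU_X$. The following facts are standard, and they also hold conditionally.

\begin{fact}\label{fact:entropy}
Let $A$ and $B$ be random variables with finitely many values.
\begin{enumerate}
\item[(i)] If the space containing $\zeta$ depends only on $A$, then $\D(\zeta\mid A,B)=\D(\zeta\mid A)+\MI(\zeta;B\mid A)$.
\item[(ii)] If $F(\zeta)$ is integrable, then $\E F(\zeta)\le\D(\zeta)+\log\int e^F\,d\gamma$. In particular, $\D(\zeta)\ge\frac12\norm{\E\zeta}^2$.
\item[(iii)] For real numbers $c_j$, we have $\E c_B+H(B)\le\log\sum_je^{c_j}$. In particular, $H(B)\le\E\log(1/q_B)$ for every probability vector $q$.
\end{enumerate}
\end{fact}

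\begin{corollary}\label{cor:test}
Let $\zeta=(\zeta_1,\dots,\zeta_L)$ be a sequence of random vectors, and let each $c_k$ be a bounded vector-valued function of $A,\zeta_1,\dots,\zeta_{k-1}$. Then
\[
\D(\zeta\mid A)\ge\E\sum_{k=1}^L\Bigl(\frac{\ip{c_k}{\zeta_k}}{\sqrt L}-\frac{\norm{c_k}^2}{2L}\Bigr).
\]
\end{corollary}

\begin{proof}
Fix $A$. Integrating out $\zeta_L,\dots,\zeta_1$ in turn shows that the exponential of the sum has integral $1$ under $\gamma$. Apply Fact~\ref{fact:entropy}(ii).
\end{proof}

Our main tool is the following inequality.

\begin{theorem}[Entropic Brascamp--Lieb inequality; {\cite{CC09}, \cite[Section~3.4]{Leh13}}]\label{thm:bl}
Let $Q_1,\dots,Q_m$ be orthogonal projections and $c_1,\dots,c_m\ge0$, with $\sum_ic_iQ_i=\Id$. Then $\sum_ic_i\,\D(Q_i\zeta)\le\D(\zeta)$ for every random vector $\zeta$.
\end{theorem}

The hypothesis can be weakened to $\sum_ic_iQ_i\preceq\Id$. Indeed, the difference is a nonnegative combination of projections, and the extra terms are nonnegative.

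\begin{corollary}[Edge inequality]\label{cor:edge}
Let $(X,Y)$ be a random edge, and let $\zeta$ be a random vector in $\R^d$ on the same probability space. Then
\[
\D(P_X\zeta\mid X,Y)+\D(P_Y\zeta\mid X,Y)+\tfrac12\bigl(\E\ip{\zeta}{s_{XY}}\bigr)^2\le\tfrac32\,\D(\zeta\mid X,Y).
\]
Without the squared term, the same holds for $\zeta\in(\R^d)^L$, with the projections acting on each of the $L$ entries.
\end{corollary}

\begin{proof}
Condition on $(X,Y)$ and apply Theorem~\ref{thm:bl} to the three projections in \eqref{eq:frame}, each with coefficient $\frac23$. Bound the one-dimensional term by Fact~\ref{fact:entropy}(ii) and Jensen's inequality. For the second claim, use the $L$-fold direct sums of $P_X$ and $P_Y$.
\end{proof}

\section{Finding a Large Independent Set}\label{sec:main}

Table~\ref{tab:params} collects the parameters.

\begin{table}[ht]
\centering\small
\caption{Parameters of Section~\ref{sec:main}.}
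\label{tab:params}
\begin{tabular}{lll}
\hline
Symbol & Value & Role\\
\hline
$t$ & $\sqrt{0.2598\log n}$ & speed of the drift; $e^{t^2/2}=n^{0.1299}$\\
$b$ & $4.6\,t$ & inverse temperature of the soft maximum\\
$\alpha$ & $1/4$ & weight of the neighborhood drift\\
$\kappa$ & $\log^2n$ & penalty for nonuniform vertex marginals\\
$L$ & $n^5$ & length of the walk\\
$\Theta$ & $\exp(t^2/2+t^{3/2})$ & cap on the likelihood ratio\\
$\lambda,\ \eta$ & $2.5\,t,\ 1.13$ & multipliers used only in the analysis\\
\hline
\end{tabular}
\end{table}

We may assume that $G$ has a perfect matching. To see this, compute a maximal matching. If it misses half of the vertices, they form an independent set and we are done. Otherwise, pass to the subgraph induced by the matched vertices. Fix a framed vector coloring of $G$.

\subsection{Prices and Neighborhood Values}

Let $q$ be a symmetric probability vector on $\vec E$ and $\omega$ a probability vector on $V$, both with positive entries. Define the \emph{prices}
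\[
\pi_{xy}=-\tfrac12\log q_{xy}-\kappa\log(n\omega_x)-\kappa\log(n\omega_y),
\]
and put
\[
Z(g)=\sum_{(x,y)\in\vec E}\exp\bigl(2b\ip{g}{s_{xy}}+\pi_{xy}\bigr),\qquad\Psi=\E_{g\sim\gamma}\log Z(g).
\]
The \emph{Gibbs triple} $(g,X,Y)$ is obtained by drawing $g\sim\gamma$, and then choosing $(X,Y)$ with probability proportional to its term in $Z(g)$. It has the same law as $(-g,Y,X)$. We write $p$ for the law of $(X,Y)$ and $\mu$ for the law of $X$.

\begin{lemma}\label{lem:cross}
Every symmetric random edge $(X,Y)$ satisfies
\begin{equation}\label{eq:cross}
\E\pi_{XY}\ge\tfrac12H(X,Y)-2\kappa\bigl(\log n-H(X)\bigr).
\end{equation}
Moreover, $Z(g)\ge1$ for all $g$, and $\pi_{xy}\le\Psi$ for all $(x,y)\in\vec E$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:cross} follows by applying Fact~\ref{fact:entropy}(iii) to $q$ and to $\omega$. Next, $\log Z(g)$ is at least the average exponent over both orientations of the edges of a perfect matching. The terms involving $g$ cancel, and the average price is nonnegative by \eqref{eq:cross}. Finally, take expectations in $\log Z(g)\ge2b\ip{g}{s_{xy}}+\pi_{xy}$.
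\end{proof}

We choose $q$ and $\omega$ to agree with the marginals that they generate.

\begin{lemma}\label{lem:prices}
In polynomial time and with probability $1-o(1)$, one can find $q$ and $\omega$ such that
\[
\Psi=O(\log n),\qquad\norm{p-q}_1\le1/n,\qquad\norm{\mu-\omega}_1\le1/n.
\]
\end{lemma}

Fix such $q$ and $\omega$. The \emph{soft maximum} and the \emph{neighborhood value} of a vertex $x$ are
\[
M_x(z)=\log\sum_{y\in N(x)}\exp\bigl(b\ip{z}{r_{xy}}+\pi_{xy}\bigr),\qquad
\Lambda_x=-2\log\E_{g\sim\gamma}\,e^{-M_x(g)/2}.
\]
Note that $M_x(z)$ depends only on $P_xz$. The next lemma says that a computable drift nearly attains $\Lambda_x$.

\begin{lemma}\label{lem:drift}
In polynomial time and with probability $1-o(1)$, one can construct polynomial-time computable maps $u_{x,k}:\cU_x\to\cU_x$, for $x\in V$ and $1\le k\le L$, with the following properties. All their values have norm at most $b/2$. If $\xi_1,\dots,\xi_L$ are independent standard Gaussian vectors and
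\begin{equation}\label{eq:walk}
z_0=0,\qquad u_k=u_{x,k}(z_{k-1}),\qquad z_k=z_{k-1}+\frac{u_k}L+\frac{P_x\xi_k}{\sqrt L},
\end{equation}
then, for every $x\in V$,
\[
\E\Bigl[M_x(z_L)+\frac1L\sum_{k=1}^L\norm{u_k}^2\Bigr]\le\Lambda_x+1.
\]
\end{lemma}

Lemmas~\ref{lem:prices} and~\ref{lem:drift} are proved in Appendix~\ref{sec:impl}. From now on, the prices and the maps $u_{x,k}$ are fixed and satisfy these lemmas.

\subsection{The Algorithm \textsc{DriftRounding}}

\begin{algorithm}[H]
\caption{\textsc{DriftRounding}}
\label{alg:round}
\begin{algorithmic}[1]
\Require a framed vector coloring of $G$ and the maps $u_{x,k}$
\Ensure an independent set $I$
\State Draw $W=(w_1,\dots,w_L)$ with independent standard Gaussian entries in $\R^d$
\For{$x\in V$}
  \State $z_0\gets0$
  \For{$k=1$ to $L$}
    \State $u_k\gets u_{x,k}(z_{k-1})$, \quad $\tau_k\gets\sqrt{t^2-\alpha^2\norm{u_k}^2}$, \quad $m_k\gets\tau_kv_x+\alpha u_k$
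    \State $\xi_k\gets w_k-m_k/\sqrt L$, \quad $z_k\gets z_{k-1}+u_k/L+P_x\xi_k/\sqrt L$
  \EndFor
  \State $\rho_x(W)\gets\exp\bigl(\sum_k\ip{m_k}{w_k}/\sqrt L-t^2/2\bigr)$
  \State Independently make $x$ a candidate with probability $\min\{1,\rho_x(W)/\Theta\}$
\EndFor
\State Compute a maximal matching $\cM$ of the subgraph induced by the candidates
\State \Return the set $I$ of unmatched candidates
\end{algorithmic}
\end{algorithm}

The output is independent because $\cM$ is maximal. Since $\alpha\norm{u_k}\le0.575\,t$, we have $\tau_k>0.818\,t$. Therefore
\begin{equation}\label{eq:tau}
\tau_k=t-\frac{\alpha^2\norm{u_k}^2}{t+\tau_k}\ge t-\frac{\norm{u_k}^2}{29.08\,t}.
\end{equation}

Call a distribution $\mu'$ on $V$ \emph{flat} if $\mu'(x)\le(1+3/\kappa)/n$ for all $x$. The analysis consists of the following two estimates.

\begin{lemma}[Upper bound]\label{lem:upper}
Every flat distribution $\mu'$ satisfies
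\[
\E_{x\sim\mu'}\Lambda_x\le2\log n+2.645\,t^2+o(\log n).
\]
\end{lemma}

\begin{lemma}[Lower bound]\label{lem:lower}
If the output of Algorithm~\ref{alg:round} satisfies $\E|I|\le n/(\kappa\Theta)$, then some flat distribution $\mu'$ satisfies
\[
\E_{x\sim\mu'}\Lambda_x\ge\tfrac12\log n+8.422\,t^2-o(\log n).
\]
\end{lemma}

We first deduce the theorem from these estimates.

\begin{proof}[Proof of Theorem~\ref{thm:is}]
If $\E|I|\le n/(\kappa\Theta)$, the two lemmas give
\[
1.5\log n\ge5.777\,t^2-o(\log n)\ge1.5008\log n-o(\log n),
\]
which is false for large $n$. Hence $\E|I|>n/(\kappa\Theta)=n^{0.8701-o(1)}$.

Since $|I|\le n$, one run has $|I|\ge\frac12\E|I|$ with probability at least $\E|I|/(2n)\ge1/n$. A trial consisting of the preprocessing and $n$ runs therefore succeeds with probability at least $1-1/e-o(1)\ge\frac12$. Return the largest set found in $O(C\log n)$ independent trials.
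\end{proof}

\subsection{The Upper Bound}

In this subsection, $(g,X,Y)$ is the Gibbs triple. We start with two consequences of the choice of prices.

\begin{lemma}\label{lem:gibbs}
We have $\E\pi_{XY}\le\frac12H(X,Y)+o(1)$ and $\norm{\mu-\unif}_1=o(1)$.
\end{lemma}

\begin{proof}
Since $\pi_{xy}\le\Psi=O(\log n)$ and every vertex has a neighbor, all the numbers $\log(1/q_{xy})$ and $\kappa\log(1/\omega_x)$ lie in $[0,O(\log^3n)]$. When we average them, we may thus replace $p$ by $q$ and $\mu$ by $\omega$, with error $o(1)$. This gives
\[
\E\pi_{XY}=\tfrac12H(q)-2\kappa(\log n-H(\omega))+o(1).
\]
Two distributions on at most $n^2$ points at $\ell_1$-distance at most $1/n$ have entropies within $O(\log n/n)$. Hence \eqref{eq:cross} holds with equality up to $o(1)$, which proves the first claim.

By the definition of the Gibbs triple,
\[
0\le\Psi=2b\,\E\ip{g}{s_{XY}}+H(X,Y\mid g)+\E\pi_{XY}.
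\]
The expected maximum of at most $n^2$ standard Gaussian variables is $O(\sqrt{\log n})$, so the first two terms on the right are $O(\log n)$. Therefore $\kappa(\log n-H(X))=O(\log n)$. Thus $\KL(\mu\,\|\,\unif)=O(1/\log n)$, and Pinsker's inequality gives the second claim.
\end{proof}

\begin{lemma}\label{lem:crude}
Let $\pi_x^*=\max_{y\in N(x)}\pi_{xy}$. For every $x\in V$,
\[
|\Lambda_x-\pi_x^*|=O(\log n)\qquad\text{and}\qquad\log\mu(x)-O(\log n)\le\Lambda_x\le O(\log n).
\]
\end{lemma}

\begin{proof}
Directly from the definition,
\begin{equation}\label{eq:crude}
|M_x(z)-\pi_x^*|\le\log n+b\max_{y\in N(x)}|\ip{z}{r_{xy}}|.
\end{equation}
Jensen's inequality gives $\Lambda_x\le\E_\gamma M_x\le\pi_x^*+O(\log n)$. Keeping only the term of largest price in $M_x$ gives $\Lambda_x\ge\pi_x^*-b^2/4$. This proves the first claim.

We have $\pi_x^*\le\Psi=O(\log n)$. Since $Z\ge1$, we also have $\mu(x)\le n\exp(\pi_x^*+2b^2)$. The second claim follows.
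\end{proof}

The next lemma is the first use of the edge inequality.

\begin{lemma}\label{lem:budget}
The Gibbs triple satisfies $\E\Lambda_X\le2\log n+b^2/8+o(1)$.
\end{lemma}

\begin{proof}
Let $Q(y\mid x,g)=\exp(b\ip{g}{r_{xy}}+\pi_{xy}-M_x(g))$. This is a distribution on $N(x)$ that depends on $g$ only through $P_xg$. Put
\[
\psi=\E\ip{g}{r_{XY}},\quad h=H(Y\mid X),\quad S=\D(P_Xg\mid X),\quad R=\E\log\frac1{Q(Y\mid X,g)}.
\]
By \eqref{eq:split}, the logarithms of $Q(y\mid x,g)$ and $\Prb[Y=y\mid X=x,g]$ differ by at most $6bn^{-3}\norm{g}$. Together with Fact~\ref{fact:entropy}(iii), this gives
\begin{equation}\label{eq:R}
H(Y\mid X,P_Xg)\le R\le H(Y\mid X,g)+o(1).
\end{equation}
We now estimate each term of the edge inequality.

First, $H(X\mid g)\ge H(X\mid Y,g)=H(Y\mid X,g)$ by symmetry. So $H(X,Y\mid g)\ge2R-o(1)$. As $g$ is a standard Gaussian vector,
\[
\D(g\mid X,Y)=H(X,Y)-H(X,Y\mid g)\le H(X)+h-2R+o(1).
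\]
Second, symmetry, the chain rule, and \eqref{eq:R} give
\[
\D(P_Yg\mid X,Y)=\D(P_Xg\mid X,Y)=S+\MI(P_Xg;Y\mid X)\ge S+h-R.
\]
Third, $\E\ip{g}{v_X}=-\E\ip{g}{v_Y}$ by symmetry. Hence \eqref{eq:residual} gives $\E\ip{g}{s_{XY}}=2\psi+O(n^{-2})$. Since $\frac12a^2\ge\frac b2a-\frac{b^2}8$ for all real $a$,
\[
\tfrac12\bigl(\E\ip{g}{s_{XY}}\bigr)^2\ge b\psi-\frac{b^2}8-o(1).
\]
Substituting these three estimates into Corollary~\ref{cor:edge} and rearranging, we obtain
\begin{equation}\label{eq:budget}
b\psi+R+\frac h2+2S\le\frac32H(X)+\frac{b^2}8+o(1).
\end{equation}

Finally, apply Fact~\ref{fact:entropy}(ii) with $F=-M_x/2$ to the law of $P_xg$ given $X=x$. Averaging over $x$,
\begin{align*}
\E\Lambda_X&\le\E M_X(g)+2S\\
&=b\psi+R+\E\pi_{XY}+2S&&\text{(definition of $R$)}\\
&\le b\psi+R+\tfrac12H(X)+\tfrac12h+2S+o(1)&&\text{(Lemma~\ref{lem:gibbs})}\\
&\le2H(X)+b^2/8+o(1)&&\text{(by \eqref{eq:budget}).}
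\end{align*}
Since $H(X)\le\log n$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
By flatness and Lemma~\ref{lem:gibbs}, $\norm{\mu'-\mu}_1=o(1)$. Lemma~\ref{lem:crude} gives
\[
\sum_x(\mu'(x)-\mu(x))\Lambda_x\le O(\log n)\norm{\mu'-\mu}_1+\sum_x(\mu(x)-\mu'(x))_+\log\frac1{\mu(x)}.
\]
In the last sum, the vertices with $\mu(x)\ge n^{-2}$ contribute at most $2\norm{\mu'-\mu}_1\log n$, and the others contribute at most $2n^{-1}\log n$. So the right-hand side is $o(\log n)$. Now use Lemma~\ref{lem:budget} and $b^2/8=2.645\,t^2$.
\end{proof}

\subsection{Failed Rounding}

For the rest of this section, assume that $\E|I|\le n/(\kappa\Theta)$.

In Algorithm~\ref{alg:round}, the vector $m_k$ depends only on $x$ and $w_1,\dots,w_{k-1}$. It has norm $t$, because $u_k\perp v_x$. Hence $\rho_x$ is a probability density with respect to $\gamma$. Under the law $\rho_x\gamma$, the vectors $\xi_1,\dots,\xi_L$ computed for $x$ are independent standard Gaussians. Let $\Prb_0$ be the law of $(X,W)$ in which $X$ is uniform and $W\sim\rho_X\gamma$.

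\begin{lemma}\label{lem:coupling}
There is a random triple $(W,X,Y)$ with $(X,Y)\in\vec E$ that has the same law as $(W,Y,X)$, and such that the density of $(X,W)$ with respect to $\unif\otimes\gamma$ is at most $(1+3/\kappa)\min\{\rho_x(w),\Theta\}$.
\end{lemma}

\begin{proof}
Consider the measure
\[
\frac\Theta n\,\Prb[xy\in\cM\mid W=w]\,\gamma(dw)
\]
on triples $(w,x,y)$. It is symmetric in $x$ and $y$. Each candidate either lies in $I$ or has exactly one partner. So the sum over $y$ equals
\[
\frac1n\Bigl(\min\{\rho_x(w),\Theta\}-\Theta\,\Prb[x\in I\mid W=w]\Bigr)\gamma(dw).
\]
Under $\rho_x\gamma$, the variable $\log\rho_x=t^2/2+\sum_k\ip{m_k}{\xi_k}/\sqrt L$ is Gaussian with mean $t^2/2$ and variance $t^2$. It exceeds $\log\Theta$ with probability at most $e^{-t/2}\le1/\kappa$. Hence $\int\min\{\rho_x,\Theta\}\,d\gamma\ge1-1/\kappa$, and the total mass is at least
\[
1-\frac1\kappa-\frac\Theta n\E|I|\ge1-\frac2\kappa.
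\]
Normalizing the measure proves the lemma.
\end{proof}

From now on, $(W,X,Y)$ is this triple, and $u_k,\tau_k,\xi_k,z_k$ are the values that the algorithm computes from $W$ for the vertex $X$. We write $\xi=(\xi_1,\dots,\xi_L)$.

\begin{corollary}\label{cor:transfer}
The following statements hold.
\begin{enumerate}
\item[(i)] The law of $X$ is flat, and $\log n-H(X)\le3/\kappa$.
\item[(ii)] $\D(W\mid X)\le\log\Theta+1$ and $\D(P_X\xi\mid X)\le1$.
\item[(iii)] Every function $F$ of $(X,W)$ satisfies $|\E F-\E_0F|\le\sqrt{3/\kappa}\,(\E_0F^2)^{1/2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The law of $(X,W)$ has a density $\varphi\le1+3/\kappa$ with respect to $\Prb_0$, which gives (i). Its density with respect to $\unif\otimes\gamma$ is at most $(1+3/\kappa)\Theta$, which gives the first half of (ii). The map $(X,W)\mapsto(X,\xi)$ sends $\Prb_0$ to $\unif\otimes\gamma$, and projection does not increase relative entropy. This gives the second half. For (iii), use Cauchy--Schwarz and $\E_0(\varphi-1)^2=\E_0\varphi^2-1\le3/\kappa$.
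\end{proof}

\subsection{The Lower Bound}

The projected recursion in Algorithm~\ref{alg:round} reads
\begin{equation}\label{eq:projected}
P_Xw_k=P_X\xi_k+\alpha u_k/\sqrt L.
\end{equation}
By induction, given $X$, the first $k$ entries of $P_XW$ and of $P_X\xi$ determine each other. They also determine $z_k$ and $u_{k+1}$. Define
\begin{gather*}
h=H(Y\mid X),\qquad J=\MI(P_XW;Y\mid X)=\MI(P_X\xi;Y\mid X),\\
\cT=\E\,\frac1L\sum_k\tau_k,\qquad\cE=\E\,\frac1L\sum_k\norm{u_k}^2,\qquad\cC=\E\,\frac1L\sum_k\ip{u_k}{r_{XY}}.
\end{gather*}
We first compute some projections. Put $\bar w=\sum_kw_k/\sqrt L$ and $\bar\xi=\sum_k\xi_k/\sqrt L$.

\begin{lemma}\label{lem:proj}
We have
\begin{gather*}
\E\ip{\bar\xi}{r_{XY}}=\sqrt3\,\cT-\alpha\cC+o(1),\qquad
\E\ip{z_L}{r_{XY}}=\sqrt3\,\cT+(1-\alpha)\cC+o(1),\\
\E\sum_k\ip{u_k}{\xi_k}/\sqrt L=o(\log n).
\end{gather*}
\end{lemma}

\begin{proof}
By construction,
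\[
\bar w=\bar\xi+\frac1L\sum_k(\tau_kv_X+\alpha u_k),\qquad z_L=P_X\bar\xi+\frac1L\sum_ku_k.
\]
Under $\Prb_0$, the variable $\ip{\bar\xi}{v_X}$ is a standard Gaussian. So Corollary~\ref{cor:transfer}(iii) gives $\E\ip{\bar w}{v_X}=\cT+o(1)$. By symmetry, $\E\ip{\bar w}{v_Y}$ has the same value. Since $\E\norm{\bar w}=O(n)$, equation \eqref{eq:residual} yields $\E\ip{\bar w}{r_{XY}}=\sqrt3\,\cT+o(1)$. The first two claims now follow from $v_X\perp r_{XY}$.

Under $\Prb_0$, the sum in the third claim has mean zero and second moment at most $b^2/4$. Apply Corollary~\ref{cor:transfer}(iii) again.
\end{proof}

The next three lemmas bound $\E\Lambda_X$, $h$, and $J$ from below, in that order.

\begin{lemma}\label{lem:value}
We have
\[
\E\Lambda_X\ge\tfrac12\log n+b\bigl(\sqrt3\,\cT+(1-\alpha)\cC\bigr)+\cE+\tfrac32h-J-o(\log n).
\]
\end{lemma}

\begin{proof}
Let $F=M_X(z_L)+\frac1L\sum_k\norm{u_k}^2-\Lambda_X$. Under $\Prb_0$, the sequence $z_k$ is the walk \eqref{eq:walk}, so $\E_0F\le1$ by Lemma~\ref{lem:drift}. Also $|\ip{z_L}{r_{Xy}}|\le b/2+|\ip{\bar\xi}{r_{Xy}}|$ for each neighbor $y$. Hence \eqref{eq:crude} and Lemma~\ref{lem:crude} give $\E_0F^2=O(\log^2n)$. By Corollary~\ref{cor:transfer}(iii),
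\[
\E\Lambda_X\ge\E M_X(z_L)+\cE-o(\log n).
\]
Condition on $(X,P_XW)$, which determines $z_L$, and apply Fact~\ref{fact:entropy}(iii) to $Y$. Since $H(Y\mid X,P_XW)=h-J$,
\[
\E M_X(z_L)\ge b\,\E\ip{z_L}{r_{XY}}+\E\pi_{XY}+h-J.
\]
By \eqref{eq:cross} and Corollary~\ref{cor:transfer}(i), $\E\pi_{XY}\ge\frac12\log n+\frac12h-O(1)$. Lemma~\ref{lem:proj} completes the proof.
\end{proof}

\begin{lemma}\label{lem:surplus}
We have $\frac32h\ge2J+\alpha^2\cE-\frac34t^2-o(\log n)$.
\end{lemma}

\begin{proof}
This is the second use of the edge inequality. By symmetry and Corollary~\ref{cor:edge},
\[
2\,\D(P_XW\mid X,Y)\le\tfrac32\,\D(W\mid X,Y).
\]
On the right, the chain rule and Corollary~\ref{cor:transfer}(ii) give
\[
\D(W\mid X,Y)=\D(W\mid X)+\MI(W;Y\mid X)\le\tfrac12t^2+h+o(\log n).
\]
On the left, $\D(P_XW\mid X,Y)=\D(P_XW\mid X)+J$. Apply Corollary~\ref{cor:test} to $P_XW$, with $A=X$ and $c_k=\alpha u_k$. By \eqref{eq:projected} and Lemma~\ref{lem:proj},
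\[
\D(P_XW\mid X)\ge\alpha\,\E\sum_k\frac{\ip{u_k}{\xi_k}}{\sqrt L}+\alpha^2\cE-\frac{\alpha^2}2\cE=\frac{\alpha^2}2\cE-o(\log n).
\]
Combining these estimates proves the lemma.
\end{proof}

\begin{lemma}\label{lem:info}
We have
\[
J\ge\lambda\bigl(\sqrt3\,\cT-\alpha\cC\bigr)-\frac{\lambda^2}2-\lambda\eta\,\cC-\frac{\eta^2}2\cE-o(\log n).
\]
\end{lemma}

\begin{proof}
By the chain rule and Corollary~\ref{cor:transfer}(ii), $J\ge\D(P_X\xi\mid X,Y)-1$. Apply Corollary~\ref{cor:test} to $P_X\xi$, with $A=(X,Y)$ and $c_k=\lambda r_{XY}+\eta u_k\in\cU_X$. This gives
\[
\D(P_X\xi\mid X,Y)\ge\lambda\,\E\ip{\bar\xi}{r_{XY}}+\eta\,\E\sum_k\frac{\ip{u_k}{\xi_k}}{\sqrt L}-\frac12\bigl(\lambda^2+2\lambda\eta\,\cC+\eta^2\cE\bigr).
\]
Now use Lemma~\ref{lem:proj}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $\mu'$ be the law of $X$, which is flat. Substituting Lemma~\ref{lem:surplus} and then Lemma~\ref{lem:info} into Lemma~\ref{lem:value}, we get
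\begin{multline}\label{eq:final}
\E\Lambda_X\ge\frac12\log n+\sqrt3(b+\lambda)\,\cT+\bigl(b(1-\alpha)-\lambda\alpha-\lambda\eta\bigr)\cC\\
+\Bigl(1+\alpha^2-\frac{\eta^2}2\Bigr)\cE-\frac{\lambda^2}2-\frac34t^2-o(\log n).
\end{multline}
The coefficient of $\cC$ is $(3.45-0.625-2.825)\,t=0$. The coefficient of $\cE$ is $0.42405$. Since $12.297<7.1\sqrt3<12.298$, inequality \eqref{eq:tau} gives
\[
\sqrt3(b+\lambda)\,\cT\ge12.297\,t^2-\frac{12.298}{29.08}\,\cE\ge12.297\,t^2-0.423\,\cE.
\]
The total coefficient of $\cE\ge0$ is therefore positive, and we may drop that term. This leaves
\[
\E\Lambda_X\ge\tfrac12\log n+(12.297-3.125-0.75)\,t^2-o(\log n)=\tfrac12\log n+8.422\,t^2-o(\log n).\qedhere
\]
\end{proof}

\section{Conclusion}

We have lowered the exponent for coloring $3$-colorable graphs in polynomial time from $0.1537$ to $0.13$, using SDP rounding alone.

We have not settled the conjecture of~\cite{DKYY26} that every positive exponent is achievable, and tuning our parameters cannot settle it. Even in the case $\cC=\cE=0$ and $\cT=t$, a contradiction between \eqref{eq:final} and Lemma~\ref{lem:budget} needs
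\[
\frac32\log n<\sqrt3(b+\lambda)t-\frac{\lambda^2}2-\frac{b^2}8-\frac34t^2.
\]
The right-hand side is at most $\frac{27}4t^2$ for all $b$ and $\lambda$, so $e^{t^2/2}>n^{1/9}$. Reaching $n^{1/9+o(1)}$ colors is a natural next goal.

\section*{Relation to Recent Preprints}

The closest work is~\cite{DKYY26}. Its authors introduced the SDP constraint that bounds the correlation between the residual spaces of adjacent vertices by $\frac12$, and they use it through a Gaussian H\"older inequality. Condition \eqref{eq:frame} is a variant of their constraint, and our edge inequality is an entropic counterpart of that step. Their local-maximum rule also benefits from Gaussian vectors on which a whole neighborhood is low, an effect that our drift produces explicitly.

Makarychev and Makarychev~\cite{MM26} and the authors of~\cite{DKYY26} control the lower tail of a neighborhood maximum with Ehrhard's inequality. Lemma~\ref{lem:info} plays that role here. Deleting a maximal matching is a standard form of the rounding of~\cite{KMS98}, used in~\cite{ACC06,BHL27}. The drift in Lemma~\ref{lem:drift} is a discretization of F\"ollmer's drift, and the variational formula behind it is due to Bou\'e--Dupuis and Borell; see~\cite{Leh13}.

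\appendix

\section{Polynomial-Time Implementation}\label{sec:impl}

\subsection{Solving the SDP}\label{sec:impl-sdp}

\begin{proof}[Proof of Lemma~\ref{lem:sdp}]
The variable is the Gram matrix $\Gamma$ of the vectors $v_x$, the vectors $r_{xy}$, and one vector $s_{xy}$ per edge. There are at most $2n^2$ vectors. The unit norms and \eqref{eq:residual} are linear conditions on $\Gamma$.

An operator and its adjoint have the same norm. So \eqref{eq:frame} is equivalent to
\[
\norm{a+a'+a''}^2\le\tfrac32\bigl(\norm{a}^2+\norm{a'}^2+\norm{a''}^2\bigr)\qquad(a\in\cU_x,\ a'\in\cU_y,\ a''\in\R s_{xy}).
\]
Let $\Gamma_{xy}$ be the Gram matrix of the residuals at $x$, the residuals at $y$, and $s_{xy}$. Let $\Gamma^\circ_{xy}$ be its block-diagonal part with respect to these three groups. The condition is then the linear matrix inequality $\frac32\Gamma^\circ_{xy}-\Gamma_{xy}\succeq0$.

Given a $3$-coloring, map the colors to three unit vectors at $120^\circ$ in the plane, and define $r_{xy}$ and $s_{xy}$ so that the errors in \eqref{eq:residual} vanish. The three projections in \eqref{eq:frame} are onto the lines perpendicular to the three color vectors, and they sum to $\frac32\Id$. Call the resulting Gram matrix $\Gamma_0$.

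Let $\delta=n^{-6}/4$. The matrix $(1-\delta)\Gamma_0+\delta\,\Id$ satisfies all equality constraints. Its eigenvalues are at least $\delta$, its squared errors in \eqref{eq:residual} are at most $\frac83\delta=\frac23n^{-6}$, and each matrix inequality holds with slack $\frac\delta2\Id$. Thus the bounded feasible region contains a ball of radius $n^{-O(1)}$ in the affine space defined by the equalities. The ellipsoid method~\cite{GLS88} finds a feasible point in polynomial time, and we factor it to obtain the vectors.
\end{proof}

\subsection{Computing the Prices}

\begin{proof}[Proof of Lemma~\ref{lem:prices}]
Write $q_{xy}\propto e^{-2\ell_{xy}}$ and $\omega_x\propto e^{-a_x/\kappa}$. As a function of $(\ell,a)\in\R^{\vec E}\times\R^V$,
\[
\Psi=\E_{g\sim\gamma}\log\sum_{(x,y)}e^{2b\ip{g}{s_{xy}}+\ell_{xy}+a_x+a_y}+\frac12\log\sum_{(x,y)}e^{-2\ell_{xy}}+2\kappa\log\Bigl(\frac1n\sum_xe^{-a_x/\kappa}\Bigr).
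\]
The Hessians of the three terms have norms at most $3$, $2$, and $2$. When $\ell$ is symmetric, the gradient is $(p-q,\,2(\mu-\omega))$, and $\Psi\ge0$ by Lemma~\ref{lem:cross}. At the origin, $\Psi=O(\log n)$.

Run gradient descent from the origin. Each $p_{xy}$ is the mean of a computable $[0,1]$-valued function of $g$. By Hoeffding's inequality, polynomially many samples give an estimate $\widehat\nabla$ of the gradient with Euclidean error at most $n^{-3}$, except with probability $e^{-n}$. We symmetrize its $\ell$-part, which does not increase the error.

If $\norm{\widehat\nabla}\le4n^{-3}$, stop. Otherwise, move by $-\widehat\nabla/7$. This decreases $\Psi$ by at least $\norm{\widehat\nabla}^2/28$, so we stop within $O(n^6\log n)$ steps. We abort if this limit is exceeded. At termination, $\Psi=O(\log n)$ and $\norm{\nabla\Psi}\le5n^{-3}$. The $\ell_1$ bounds follow by Cauchy--Schwarz.
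\end{proof}

\subsection{Computing the Drift}

We use three classical results.
\begin{itemize}
\item Marginals of log-concave functions are log-concave~\cite{Pre73}.
\item If $F$ is $c$-Lipschitz, then $\E_\gamma e^F\le\exp(\E_\gamma F+c^2/2)$~\cite[Chapter~5]{BGL14}.
\item If $\phi=e^F\gamma$ is a probability measure with $F$ smooth and concave, then $\KL(\nu\,\|\,\phi)\le\frac12\E_\nu\norm{\nabla\log(d\nu/d\phi)}^2$ for every probability measure $\nu$ with a smooth positive density. This is the Bakry--\'Emery logarithmic Sobolev inequality~\cite[Chapter~5]{BGL14}.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Fix $x$ and work in $\cU_x$. The function $f=-M_x/2$ is concave, with $\norm{\nabla f}\le b/2$ and $\nabla^2f\succeq-\frac{b^2}2\Id$. For $0\le k\le L$, put
\[
f_k(z)=\log\E_{g\sim\gamma}\exp f\bigl(z+\sqrt{1-k/L}\,g\bigr).
\]
Then $f_L=f$ and $f_0(0)=-\Lambda_x/2$. Each $f_k$ is concave. Its gradient is a weighted average of gradients of $f$, and its Hessian is a weighted average of Hessians of $f$ plus a covariance matrix. Hence $\norm{\nabla f_k}\le b/2$, and $\nabla f_k$ is $b^2$-Lipschitz.

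\paragraph{Estimating the gradient.}
For each $k$, draw and store $K=n^6$ independent standard Gaussian vectors $g_1,\dots,g_K$. With $y_j=z+\sqrt{1-k/L}\,g_j$, define
\[
u_{x,k}(z)=\frac{\sum_je^{f(y_j)}\nabla f(y_j)}{\sum_je^{f(y_j)}}.
\]
This vector lies in $\cU_x$ and has norm at most $b/2$.

Fix $z$. The weights $\theta_j=e^{f(y_j)-f_k(z)}$ have mean $1$. Since $2f$ is $b$-Lipschitz, their second moment is at most $e^{b^2/2}\le n^{2.75}$. The error $u_{x,k}(z)-\nabla f_k(z)$ is the quotient of
\[
\frac1K\sum_j\theta_j\bigl(\nabla f(y_j)-\nabla f_k(z)\bigr)\qquad\text{and}\qquad\frac1K\sum_j\theta_j.
\]
The numerator has mean zero and second moment at most $b^2n^{2.75}/K$. By Chebyshev's inequality, the denominator is below $\frac12$ with probability at most $4n^{2.75}/K$. The error always has norm at most $b$. Therefore
\begin{equation}\label{eq:mse}
\E\norm{u_{x,k}(z)-\nabla f_k(z)}^2\le8b^2n^{2.75}/K=o(n^{-3}).
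\end{equation}

\paragraph{The loss in one step.}
Condition on the stored samples and on $z_{k-1}=z$, and put $u=u_{x,k}(z)$. Consider the probability measures
\[
\phi(d\zeta)=\exp\bigl(f_k(z+\zeta/\sqrt L)-f_{k-1}(z)\bigr)\gamma(d\zeta),\qquad\nu=N(u/\sqrt L,\Id).
\]
If $\zeta\sim\nu$, then $z+\zeta/\sqrt L$ has the conditional law of $z_k$. Hence
\begin{equation}\label{eq:step}
\KL(\nu\,\|\,\phi)=\frac{\norm{u}^2}{2L}-\E f_k(z_k)+f_{k-1}(z).
\end{equation}
The logarithmic Sobolev inequality and the Lipschitz bound on $\nabla f_k$ give
\[
\KL(\nu\,\|\,\phi)\le\frac1{2L}\E\norm{u-\nabla f_k(z_k)}^2\le\frac1L\Bigl(\norm{u-\nabla f_k(z)}^2+b^4\Bigl(\frac{b^2}{4L^2}+\frac dL\Bigr)\Bigr).
\]

\paragraph{Summing the losses.}
Keep the samples fixed, average \eqref{eq:step} over the walk, and sum over $k$. The sum telescopes to
\[
\frac12\Bigl(\E\Bigl[M_x(z_L)+\frac1L\sum_k\norm{u_k}^2\Bigr]-\Lambda_x\Bigr).
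\]
This quantity is nonnegative, because it is a sum of expected relative entropies. The point $z_{k-1}$ is independent of the samples stored for step $k$. So by \eqref{eq:mse} and $d/L\le2n^{-3}$, its expectation over the samples is $o(n^{-2})$. Markov's inequality and a union bound show that, with probability $1-o(1)$, it is at most $\frac12$ for every $x\in V$.
\end{proof}

\end{document}
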